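# STATIONARY RINGS OF SELF-GRAVITATING DUST

Claude

*Autonomous unpublished manuscript*

**Contents.** 1. Introduction and statement of main results. 2. The 2D rotating column. 3. 3D dust rings with Newtonian gravity. 4. 3D dust rings with relativistic gravity.

ABSTRACT. We show that a finite amount of pressureless matter, with bounded density and bounded support, can stay in equilibrium under its own gravity. We construct steady solutions of the 3D attractive Euler-Poisson equations, and stationary asymptotically flat solutions of the Einstein-dust equations, whose density is supported in a solid torus. They have any prescribed finite order of differentiability. The known non-existence theorems assume that the dust only circles an axis, whereas ours also circulates around the core of the torus. In terms of spectral dynamics, a complex spectral gap balances the attraction, and the balanced state oscillates at $\sqrt2$ times its rate of rotation, which rules out resonance.

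## 1. INTRODUCTION AND STATEMENT OF MAIN RESULTS

Dust is a fluid without pressure. In Newtonian gravity its density $\rho\ge0$ and velocity $u$ obey the attractive Euler-Poisson equations

$$\partial_t\rho+\nabla\cdot(\rho u)=0,\qquad \rho(\partial_tu+u\cdot\nabla u+\nabla\Phi)=0,\qquad \Delta\Phi=\rho,\qquad x\in\mathbb R^3,\tag{1.1}$$

with $\Phi\to0$ at infinity. In general relativity its energy density $\mu\ge0$ and four-velocity $u$ obey the Einstein-dust equations

$$\mathrm{Ric}(g)-\tfrac12\mathrm{Scal}(g)\,g=2\mu\,u^\flat\otimes u^\flat,\qquad g(u,u)=-1.\tag{1.2}$$

The units are such that $4\pi G=c=1$. Both systems are basic models of cold matter, and both are known for collapse and caustics; see [7] for (1.1) and [2] for (1.2). Our question is whether they admit an *isolated stationary body*, that is, a time-independent solution with bounded, compactly supported density in an asymptotically flat space.

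The classical stationary solutions are not of this kind. The cylinders of van Stockum [22] are infinitely long, the disk of Neugebauer and Meinel [19] is infinitely thin, and the cloud of Bonnor [4] has a singularity. Bonnor pointed out that an axisymmetric Newtonian dust body cannot be held up by rotation about its axis, since nothing opposes gravity parallel to the axis. Relativistic non-existence results, under further hypotheses, were obtained by Caporali [6], Frauendiener [11], Gürlebeck [13] and Pfister [20]. All of these concern *circular* flows, in which each particle moves on a circle about the axis. They led to the expectation that isolated stationary dust bodies do not exist. The existence theorems for rotating bodies that we know of need another source of support, such as pressure [14] or velocity dispersion [1].

We show that isolated stationary dust bodies exist in both theories.

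Consider the spectral dynamics of $M=\nabla u$. Along particle paths $M'+M^2=-\nabla^2\Phi$, so the eigenvalues $\lambda_i$ of $M$ and their sum $d$ satisfy $d'+\sum\lambda_i^2=-\rho$. For a steady body this gives

$$\int\rho\sum_i\lambda_i^2\,dx=-\int\rho^2\,dx.$$

Hence complex eigenvalues are necessary. Liu and Tadmor [17] studied the 2D repulsive problem with the force restricted to its isotropic part. They showed that the ratio of the spectral gap $\lambda_2-\lambda_1$ to the density is conserved, that the dynamics reduces to a planar system for $(\rho,d)$, and that a complex gap prevents breakdown. With the attractive sign, their reduction has a rest point that describes a rotating column of dust, and its frequency matches the divisor $n^2-2$ that governs steady deformations of the column with angular wave number $n$. We prove that the same divisor governs the full nonlocal problem, using a linearized form of the reduction for regularity near the axis of the column (Lemma 2.2). A column has one real eigendirection, its axis. We bend this axis into a large circle, and we balance the resulting inward pull by a flow along the circle.

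To state the results, write $\alpha=se^{i\theta}$ for points of the plane and $B_R=\{s<R\}$. A *profile* is a radial function $\rho_0\in C^\infty(\mathbb R^2)$ which is nonincreasing in $s$, equals $2$ on $B_{1/2}$, is positive on $B_1$ and vanishes outside $B_1$. Set

$$\Omega(s)^2:=\frac1{s^2}\int_0^s\rho_0(s')\,s'\,ds',\qquad D:=\Omega\,\partial_\theta .$$

An embedding $X$ of $\overline B_1$ in the plane carries $\rho_0$ and $D$ to

$$\varrho:=\frac{\rho_0}{\det\nabla X}\circ X^{-1},\qquad v:=(DX)\circ X^{-1},\tag{1.3}$$

where $\varrho$ is extended by zero. In cylindrical coordinates $(r,\varphi,z)$ we use the meridional variable $y=(r-1/\varepsilon,\,z)$.

**Theorem 1.1.** *[Newtonian dust rings]. Fix a profile $\rho_0$ and an integer $N\ge3$. For every sufficiently small $\varepsilon>0$ there are an embedding $X$ and a constant $\ell>0$ such that*

$$\rho=\frac{\varrho(y)}{\varepsilon r},\qquad u=v(y)+\frac{\ell}{r}\,e_\varphi\tag{1.4}$$

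*is a steady solution of (1.1). The density belongs to $C^N(\mathbb R^3)$ and its support is a solid torus. The velocity is $C^N$ on this torus and tangent to its boundary. Moreover $X\to\mathrm{id}$ in $C^N$ as $\varepsilon\to0$.*

**Theorem 1.2.** *[Relativistic dust rings]. Fix a profile $\rho_0$, an integer $N\ge3$ and a sufficiently small $\varepsilon>0$. For every sufficiently small $\kappa>0$ there is a $C^N$ solution $(g,\mu,u)$ of (1.2) on $\mathbb R\times\mathbb R^3$ with the following properties.*

*(i) It is invariant under $\partial_t$ and $\partial_\varphi$, and $\partial_t$ is timelike everywhere.*

*(ii) The support of $\mu$ in $\mathbb R^3$ is a solid torus, and $\mu=\kappa(1+o(1))\varrho(y)/(\varepsilon r)$ as $\kappa\to0$, for an embedding $X$ close to the identity.*

*(iii) It is asymptotically flat: with $g_0$ the Minkowski metric, $\partial^\gamma(g-g_0)=O(|x|^{-3/4-|\gamma|})$ for $|\gamma|\le2$.*

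*(iv) It is globally hyperbolic and causally geodesically complete.*

We add four comments.

1. The flows are not circular, since $v\not\equiv0$, so there is no conflict with the results quoted above. We do not decide the narrower relativistic question of circular flows with arbitrary differential rotation.

2. A steady Newtonian dust body with smooth boundary, and with velocity $C^1$ up to the boundary, cannot be convex. The velocity would vanish at some boundary point, forcing $\nabla\Phi=0$ there, while the attraction of a convex body points strictly inward.

3. The profile is arbitrary, so the rings form an infinite-dimensional family. The smallness of $\varepsilon$ and $\kappa$ depends on $N$. We make no claim about stability.

4. The physical picture of a thin self-gravitating toroidal vortex is due to Bliokh and Kontorovich [3], who treat it by a formal thin-ring approximation. Bending a planar flow into a ring is classical for incompressible vortices [10], and Gavrilov [12] found compactly supported incompressible steady flows of toroidal shape. The passage from Newton to Einstein in harmonic coordinates follows the approach of Heilig [14]. We know of no earlier existence proof for isolated stationary dust in either theory. □

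Section 2 shows that the rotating column is nondegenerate, apart from translations. Section 3 bends it into a ring, allowing for a small additional force, and proves Theorem 1.1. Section 4 shows that the relativistic corrections are such a force, and proves Theorem 1.2.

## 2. The 2D rotating column

### 2.1. Complex spectral gap.

Consider first the restricted model of [17] with attractive forcing,

$$M'+M^2=-\tfrac12\rho I_{2\times2},\qquad \rho'+\rho\,\mathrm{tr}M=0 .$$

The gap $\lambda_2-\lambda_1$ obeys the same linear equation as $\rho$. Therefore $\beta:=(\lambda_2-\lambda_1)^2/\rho^2$ is constant along particle paths, and

$$\rho'=-\rho d,\qquad d'=-\rho-\frac{d^2+\beta\rho^2}{2}.\tag{2.1}$$

There is a rest point with $\rho>0$ exactly when $\beta<0$, namely $(\rho,d)=(-2/\beta,0)$. It represents a rigid rotation with angular velocity $\Omega$, where $\rho=2\Omega^2$. The linearization of (2.1) there has frequency $\sqrt\rho=\sqrt2\,\Omega$. A particle feels a steady deformation with wave number $n$ at the frequency $n\Omega$, so resonance would require $n^2=2$.

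We turn to the full equations. The planar potential $\Phi_0$ of $\rho_0$ satisfies

$$\nabla\Phi_0=\Omega^2\alpha,\qquad \nabla^2\Phi_0=(\rho_0-\Omega^2)\,e_s\otimes e_s+\Omega^2e_\theta\otimes e_\theta .\tag{2.2}$$

The function $\Omega$ is smooth and positive. On the *core* $B_{1/2}$ we have $\Omega=1$, and the force is exactly isotropic. Since $\rho_0$ is nonincreasing,

$$0\le q:=\rho_0/\Omega^2\le2.\tag{2.3}$$

The vector field $\rho_0D$ is divergence free. Hence the fields (1.3) satisfy

$$\nabla_y\cdot(\varrho v)=0,\qquad (v\cdot\nabla_yv)\circ X=D^2X.\tag{2.4}$$

Let $\Psi$ be the logarithmic potential of $\varrho$, so that $\Delta_y\Psi=\varrho$. The steady planar equations become $D^2X+\nabla\Psi\circ X=0$. By (2.2), $X=\mathrm{id}$ is a solution. This is the rotating column.

Identify $\mathbb R^2$ with $\mathbb C$, put $m=N+4$, and define the real Hilbert spaces

$$\mathcal Y:=\big\{\xi\in H^m(B_1;\mathbb C):\ \xi(\bar\alpha)=\overline{\xi(\alpha)}\big\},\qquad \mathcal X:=\Big\{\xi\in\mathcal Y:\ \partial_\theta^2\xi\in\mathcal Y,\ \int\rho_0\xi=0\Big\}.$$

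We use a rotation invariant norm on $H^m$ and the graph norm on $\mathcal X$. Fourier expansion in $\theta$ shows that $\partial_\theta:\mathcal X\to H^m$ is bounded.

Fix a bounded linear extension operator from $H^m(B_1)$ to functions supported in $B_2$. For $\|\xi\|_{H^m}\le\eta_0$, with $\eta_0\le1$ small, $X=\mathrm{id}+\xi$ is a diffeomorphism of the plane which is the identity outside $B_2$. Composition with $X^{\pm1}$ is then uniformly bounded on $H^j$ for $0\le j\le m$; see [15]. In particular, $\varrho$ is bounded in $H^{m-1}(\mathbb R^2)$ and supported in $B_2$.

Our first lemma shows that the force loses no derivatives in Lagrangian variables. Let $P=\nabla\Delta^{-1}\mathrm{div}$ be the projection on gradients in $L^2(\mathbb R^2)$.

**Lemma 2.1.** *If $\eta_0$ is small and $\|\xi\|_{H^m}\le\eta_0$, then on $B_1$*

$$D^2X+\nabla\Psi\circ X=\mathcal L\xi+Q(\xi),\qquad \mathcal L\xi:=\Omega^2\partial_\theta^2\xi+\nabla^2\Phi_0\,\xi-P(\rho_0\xi),$$

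*where $\|Q(\xi)\|_{H^m}\le C\|\xi\|^2_{H^m}$.*

*Proof.* Let $\partial,\bar\partial$ be the complex derivatives, $\mathcal C=\bar\partial^{-1}$ the Cauchy transform and $\mathcal S=\partial\mathcal C$ the Beurling transform. The function $F:=\overline{\nabla\Psi}\circ X$ vanishes at infinity. Since $\bar\partial\,\overline{\nabla\Psi}=\varrho/2$, the chain rule gives the Beltrami equation

$$(1+\partial\xi)\,\bar\partial F-\bar\partial\xi\,\partial F=\rho_0/2 .$$

Thus $f:=\bar\partial F$ is supported in $\overline B_2$, $F=\mathcal Cf$, and

$$f+\partial\xi\,f-\bar\partial\xi\,\mathcal Sf=\rho_0/2.$$

The operator $\mathcal S$ is bounded on $L^2$ and on the algebra $H^{m-1}$. So this equation has a unique $L^2$ solution, given by a Neumann series which converges in $H^{m-1}$. Therefore $F\in H^m(B_1)$ is an analytic function of $\xi$.

Let $F_0=\overline{\nabla\Phi_0}$. The term linear in $\xi$ is

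$$\mathcal C\big(\bar\partial\xi\,\partial F_0-\tfrac12\rho_0\,\partial\xi\big)=\xi\,\partial F_0+\bar\xi\,\bar\partial F_0-\tfrac12\,\mathcal C\,\mathrm{div}(\rho_0\xi).$$

The identity holds because both sides decay and have the same $\bar\partial$-derivative. The right side is the complex conjugate of $\nabla^2\Phi_0\,\xi-P(\rho_0\xi)$. □

### 2.2. The linearized problem.

We say that $\xi$ has *mode* $n\ge0$ if

$$\xi=a(s)\cos n\theta\;e_s+b(s)\sin n\theta\;e_\theta .$$

The space $\mathcal Y$ is the orthogonal sum of its modes, and $\mathcal L$ preserves each of them. As a complex function, a field of mode $n$ has only the angular frequencies $1\pm n$. If $\mathcal D$ denotes $\theta$-differentiation of the polar components, then

$$\partial_\theta^2\xi=\mathcal D^2\xi+2i\,\mathcal D\xi-\xi.\tag{2.5}$$

The constant field $e_1=(1,0)$ has mode $1$, and $\mathcal Le_1=\nabla\partial_1\Phi_0-\nabla\Delta^{-1}\partial_1\rho_0=0$.

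In the core, the nonlocal force drops out of the equations for the divergence and the curl, which reduce to the linearization of the spectral dynamics.

**Lemma 2.2.** *Let $\xi\in L^2(B_1)$ have mode $n\ge1$, and suppose $\mathcal L\xi=f\in H^m(B_1)$. Then $\xi\in H^m_{loc}(B_{1/2})$.*

*Proof.* On the core, (2.2) and (2.5) give $\mathcal D^2\xi+2i\mathcal D\xi-P(\rho_0\xi)=f$. Let $\zeta=\mathrm{div}\,\xi$ and $\omega=\mathrm{curl}\,\xi$. Since $\mathrm{div}P(\rho_0\xi)=2\zeta$ and $\mathrm{curl}P(\rho_0\xi)=0$ there, we have

$$\partial_\theta^2\zeta-2\partial_\theta\omega-2\zeta=\mathrm{div}f,\qquad \partial_\theta(\partial_\theta\omega+2\zeta)=\mathrm{curl}f$$

in the sense of distributions. For $f=0$ the second equation is the linearized conservation of $\beta$. Both $\zeta$ and $\omega$ have angular frequencies $\pm n$, on which $\partial_\theta$ is invertible. Eliminating $\omega$ yields

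$$(2-n^2)\,\zeta=\mathrm{div}f+2\,\partial_\theta^{-1}\mathrm{curl}f .$$

As $n^2\ne2$, both $\zeta$ and $\omega$ lie in $H^{m-1}(B_{1/2})$. Interior regularity for the div-curl system completes the proof. □

The same divisor controls the problem at every radius.

**Lemma 2.3.** *Let $f\in L^2(B_1)$ have mode $n\ge1$, and consider solutions $\xi\in L^2(B_1)$ of mode $n$ of the equation $\mathcal L\xi=f$.*

*(i) If $n\ge2$, there is exactly one solution.*

*(ii) If $n=1$, there is a solution if and only if $\int\rho_0f=0$. It is unique up to multiples of $e_1$.*

*(iii) If $f\in H^m(B_1)$, every solution lies in $H^m(B_1)$.*

*Proof.* Let $f_1,f_2$ be the amplitudes of $f$. Write $-P(\rho_0\xi)=\nabla(V(s)\cos n\theta)$, and set

$$Y:=s\,(V_s+\rho_0a),\qquad \tau:=\ln s.$$

By (2.2) and (2.5), the equation $\mathcal L\xi=f$ reads

$$\big(\rho_0-(n^2+2)\Omega^2\big)a-2n\Omega^2b+V_s=f_1,\qquad -n\Omega^2(nb+2a)-\frac ns V=f_2 .$$

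Solving for $a$ and $b$, we obtain for $s<1$

$$(n^2-2)\,\Omega^2sa=Y+2V+s\Big(\frac2nf_2-f_1\Big),\qquad n\,\Omega^2sb=-2\Omega^2sa-V-\frac snf_2 .\tag{2.6}$$

The definition of $Y$ and the Poisson equation $\Delta(V\cos n\theta)=-\mathrm{div}(\rho_0\xi)$ give, for all $s>0$,

$$V_\tau=Y-\rho_0sa,\qquad Y_\tau=n^2V-n\rho_0sb .$$

Put $p:=q/(n^2-2)$ and substitute (2.6). Then

$$\frac{d}{d\tau}\begin{pmatrix}V\\Y\end{pmatrix}=A(\tau)\begin{pmatrix}V\\Y\end{pmatrix}+\tilde f,\qquad A:=\begin{pmatrix}-2p&1-p\\ n^2+q+4p&2p\end{pmatrix},\tag{2.7}$$

where the components of $\tilde f$ are linear combinations of $qsf_1$ and $qsf_2$.

Since $s\,ds=s^2d\tau$, we have $\tilde f\in L^2(d\tau)$, and every $L^2$ solution $\xi$ gives a solution $(V,Y)\in H^1(d\tau)$ of (2.7). Conversely, such a pair defines $\xi\in L^2(B_1)$ by (2.6). The function $V\cos n\theta$ then has gradient in $L^2(\mathbb R^2)$ and solves the Poisson equation away from the origin. A point has zero capacity, so it solves it everywhere, and $\mathcal L\xi=f$. The two problems are therefore equivalent.

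The matrix $A$ has trace $0$ and determinant $-n^2$. It is constant for $s\le1/2$ and for $s\ge1$. On each of the two half-lines, the $H^1$ solutions of (2.7) thus form a one-parameter affine family. Matching these families is a linear system of two equations in two unknowns. Hence $\frac d{d\tau}-A:H^1\to L^2$ is Fredholm of index zero, and its kernel has dimension at most one.

Let $n\ge2$ and $\tilde f=0$. By (2.3) we have $0\le p\le1$, and

$$(VY)_\tau=(1-p)Y^2+(n^2+q+4p)V^2 .$$

Integration over the line shows that $V\equiv0$, and that $Y=0$ for $s\ge1$. By uniqueness for (2.7), $Y\equiv0$. The kernel is trivial, which proves (i).

For $n=1$ the kernel is spanned by $e_1$, so the admissible $f$ form a subspace of codimension at most one. The operator $\mathcal L$ is symmetric with respect to $\rho_0\,d\alpha$. Hence this subspace lies in $\{\int\rho_0f\cdot e_1=0\}$, and the two coincide. This proves (ii).

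Finally, if $f\in H^m$, then (2.7) and (2.6) show that $a,b\in H^m(\tfrac14,1)$. Together with Lemma 2.2 this proves (iii). □

**Lemma 2.4.** *The operator $\Lambda(\xi,\sigma):=\mathcal L\xi-\sigma e_1$ is an isomorphism from $\mathcal X\times\mathbb R$ onto $\mathcal Y$.*

*Proof.* Write $\mathcal L=\Omega^2(\partial_\theta^2+Z)$, where $Z$ is bounded on $\mathcal Y$ and preserves modes. On the sum of the modes $n\ge n_0$, the inverse of $\partial_\theta^2$ has norm at most $(n_0-1)^{-2}$. For large $n_0$ a Neumann series inverts $\mathcal L$ there. It remains to treat finitely many modes.

For $n=0$ the field $\rho_0\xi$ is a gradient. So $P(\rho_0\xi)=\rho_0\xi$ and $\mathcal L\xi=-2\Omega^2\xi$, which is invertible.

For $2\le n<n_0$ we apply Lemma 2.3. For $n=1$, the number $\sigma$ is fixed by $\int\rho_0(f+\sigma e_1)=0$, and the free multiple of $e_1$ is fixed by $\int\rho_0\xi=0$. The open mapping theorem gives boundedness of the inverse. □

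## 3. 3D dust rings with Newtonian gravity

Let $\mathfrak B_\eta$ be the closed ball of radius $\eta\le\eta_0$ about the origin of $\mathcal X\times\mathbb R$, and let $\varepsilon\le1/8$. For $(\xi,\sigma)\in\mathfrak B_\eta$ define $\rho=\varrho/(1+\varepsilon y_1)$, as in (1.4), and let $\Phi$ be its Newtonian potential in $\mathbb R^3$. We regard $\Phi$ as a function of $y$. It is even in $y_2$.

With $\ell^2=\sigma\varepsilon^{-3}$, the centrifugal force $\ell^2/r^3$ equals $\sigma(1+\varepsilon y_1)^{-3}$. We therefore study the equation

$$D^2X+\nabla_y\Phi\circ X-\frac{\sigma e_1}{(1+\varepsilon X_1)^3}=\mathcal E(\xi,\sigma)\qquad\text{on }B_1 .\tag{3.1}$$

The term $\mathcal E$ vanishes in the Newtonian problem and will be used in Section 4. At first we let $\sigma$ take either sign.

**Lemma 3.1.** *There is a function $e(\varepsilon)$, tending to zero with $\varepsilon$, such that $w:=\Phi-\Psi$ satisfies $\|\nabla_yw\|_{H^m(B_2)}\le e(\varepsilon)$ on $\mathfrak B_{\eta_0}$.*

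*Proof.* Parametrize the azimuthal difference by $\varepsilon\varsigma$. Then $\nabla_y\Phi(y)=\int K_\varepsilon(y,y')\varrho(y')\,dy'$, where

$$K_\varepsilon=-\frac1{4\pi}\int_{-\pi/\varepsilon}^{\pi/\varepsilon}\nabla_y\frac1R\,d\varsigma,\qquad R^2=|y-y'|^2+4rr'\sin^2\frac{\varepsilon\varsigma}2 .$$

For $y,y'\in B_3$ we have

$$|\nabla_yR^{-1}|\le R^{-2}\le C(|y-y'|^2+\varsigma^2)^{-1}.$$

As $\varepsilon\to0$, $R^2\to|y-y'|^2+\varsigma^2$ and $\nabla_yR^2\to2(y-y')$. Hence $|K_\varepsilon|\le C/|y-y'|$, and $K_\varepsilon$ tends to the planar kernel $(y-y')/(2\pi|y-y'|^2)$. By dominated convergence the limit holds in $L^1(B_3\times B_3)$.

Since $\varrho$ is uniformly bounded, $\nabla_yw$ is bounded on $B_3$ and tends to zero in $L^1(B_3)$. So it tends to zero in $L^2(B_3)$, uniformly on $\mathfrak B_{\eta_0}$. In addition,

$$\Delta_yw+\frac{\varepsilon\,\partial_1w}{1+\varepsilon y_1}=-\varepsilon\,\frac{y_1\varrho+\partial_1\Psi}{1+\varepsilon y_1},$$

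and the right side is $O(\varepsilon)$ in $H^{m-1}(B_3)$. The interior elliptic estimate, applied to $w$ minus its mean over $B_3$, gives the claim. □

The next lemma will fix the sign of $\sigma$. Let $M_0:=\int\rho_0\,d\alpha$.

**Lemma 3.2.** *On $\mathfrak B_{\eta_0}$ we have $\int\rho_0\,(\partial_1\Phi\circ X)\,d\alpha\ge\varepsilon M_0^2/108$.*

*Proof.* The integral equals $\frac\varepsilon{2\pi}\int\rho\,\partial_r\Phi\,dx$. Symmetrizing in $x$ and $x'$ gives

$$\int\rho\,\partial_r\Phi\,dx=\frac1{8\pi}\iint\rho(x)\rho(x')\,\frac{(r+r')\big(1-\cos(\varphi-\varphi')\big)}{|x-x'|^3}\,dx\,dx' .$$

On the support, $r+r'\ge1/\varepsilon$ and $|x-x'|\le3/\varepsilon$. By axial symmetry,

$$\iint\rho(x)\rho(x')\big(1-\cos(\varphi-\varphi')\big)\,dx\,dx'=(2\pi M_0/\varepsilon)^2.$$

These three facts give the bound. □

**Lemma 3.3.** *For every small $\eta>0$ there is $\varepsilon_0(\eta)>0$ with the following property. For each $\varepsilon<\varepsilon_0$ there is $\delta_0>0$ such that, whenever $\mathcal E:\mathfrak B_\eta\to\mathcal Y$ is weakly sequentially continuous and $\sup\|\mathcal E\|_{\mathcal Y}\le\delta_0$, equation (3.1) has a solution in $\mathfrak B_\eta$ with $\sigma>0$.*

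*Proof.* By Lemma 2.1, equation (3.1) says that $(\xi,\sigma)=\Lambda^{-1}\mathcal R(\xi,\sigma)$, where

$$\mathcal R:=-Q(\xi)-\nabla_yw\circ X+\sigma\big((1+\varepsilon X_1)^{-3}-1\big)e_1+\mathcal E .$$

Each term has the reflection symmetry required in $\mathcal Y$. By Lemmas 2.1 and 3.1,

$$\|\mathcal R\|_{\mathcal Y}\le C_1\big(\eta^2+e(\varepsilon)+\varepsilon\big)+\delta_0\qquad\text{on }\mathfrak B_\eta,$$

with $C_1$ independent of $\eta$ and $\varepsilon$. Let $C_0=\|\Lambda^{-1}\|$, which is finite by Lemma 2.4. Choose successively $\eta$, $\varepsilon_0$ and $\delta_0$ so that

$$C_0C_1\eta\le\tfrac13,\qquad C_0C_1\big(e(\varepsilon)+\varepsilon\big)\le\tfrac\eta3\ \text{ for }\varepsilon<\varepsilon_0,\qquad C_0\delta_0\le\tfrac\eta3 .$$

Then $\Lambda^{-1}\mathcal R$ maps $\mathfrak B_\eta$ into itself.

Suppose $(\xi_k,\sigma_k)\rightharpoonup(\xi,\sigma)$ in $\mathfrak B_\eta$. Then $X_k\to X$ in $C^1$ and $\varrho_k\to\varrho$ uniformly. Thus $\nabla\Psi_k\circ X_k$ and $\nabla_y\Phi_k\circ X_k$ converge uniformly. Being bounded in $H^m$, they also converge weakly there. So $\Lambda^{-1}\mathcal R$ is weakly sequentially continuous. In the weak topology, $\mathfrak B_\eta$ is compact, convex and metrizable. The Schauder-Tychonoff theorem provides a fixed point.

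To find the sign of $\sigma$, integrate the first component of (3.1) against $\rho_0$. The term $D^2X$ contributes zero, and Lemma 3.2 gives

$$\sigma\int\frac{\rho_0\,d\alpha}{(1+\varepsilon X_1)^3}\ge\frac{\varepsilon M_0^2}{108}-C\delta_0 .$$

After decreasing $\delta_0$, the right side is positive. □

**Proof of Theorem 1.1:** Apply Lemma 3.3 with $\mathcal E=0$, set $\ell=\varepsilon^{-3/2}\sqrt\sigma$, and define $(\rho,u)$ by (1.4).

By (2.4), $\nabla\cdot(\rho u)=(\varepsilon r)^{-1}\nabla_y\cdot(\varrho v)=0$. The azimuthal momentum equation holds because $ru_\varphi=\ell$ is constant. The meridional momentum equation is

$$v\cdot\nabla_yv-\frac{\ell^2}{r^3}e_1+\nabla_y\Phi=0,$$

and by (2.4) this is (3.1).

The support of $\rho$ is obtained by revolving $X(\overline B_1)$ about the axis. The velocity is tangent to its boundary because $D$ is tangent to $\partial B_1$. The regularity follows from $\varrho\in H^{m-1}$, $v\in H^m$ and $m=N+4$. Letting $\eta$ tend to zero slowly with $\varepsilon$ gives $X\to\mathrm{id}$. □

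## 4. 3D dust rings with relativistic gravity

Fix $\eta$, $\varepsilon$ and $\delta_0$ as in Lemma 3.3. From now on, constants may depend on $\varepsilon$ but not on $\kappa$. Capital indices run over $0,\dots,3$.

We look for $g=g_0+h$, with Cartesian components independent of $t$. Let $H^j_\delta$ be the space with norm

$$\sum_{|\gamma|\le j}\big\|\langle x\rangle^{|\gamma|-\delta-3/2}\partial^\gamma h\big\|_{L^2(\mathbb R^3)},$$

and take $\delta=-3/4$. We use three standard facts [8, 18].

- The map $\Delta:H^j_\delta\to H^{j-2}_{\delta-2}$ is an isomorphism for $j\ge2$, because $-1<\delta<0$.
- Multiplication $H^{j_1}_{\delta_1}\times H^{j_2}_{\delta_2}\to H^j_{\delta'}$ is bounded if $j\le\min(j_1,j_2)$, $j<j_1+j_2-3/2$ and $\delta'>\delta_1+\delta_2$.
- If $h\in H^j_\delta$, then $|\partial^\gamma h|\le C\|h\|\langle x\rangle^{\delta-|\gamma|}$ for $|\gamma|\le j-2$.

### 4.1. The metric.

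Let $(\xi,\sigma)\in\mathfrak B_\eta$. Take $\rho,v,\Phi$ as in Section 3, and put $\ell:=\varepsilon^{-3/2}\sqrt{\max(\sigma,0)}$. For small $h$, define a vector field $W$ on the support of $\rho$ by

$$W=W^t\partial_t+W^\varphi\partial_\varphi+\sqrt\kappa\,v,\qquad g(W,\partial_t)=-1,\qquad g(W,\partial_\varphi)=\sqrt\kappa\,\ell .\tag{4.1}$$

The two conditions determine $W^t$ and $W^\varphi$ as smooth functions of $(x,h,\sqrt\kappa v,\sqrt\kappa\ell)$. Set

$$T:=\frac{\kappa\rho}{\sqrt{-\det g}}\;W^\flat\otimes W^\flat .\tag{4.2}$$

Let $H^I:=g^{JK}\Gamma^I_{JK}$, where $\Gamma^I_{JK}$ are the Christoffel symbols. Recall (see [21, §10.2]) that

$$\mathrm{Ric}_{IJ}=-\tfrac12g^{KL}\partial_K\partial_Lg_{IJ}+\mathcal Q_{IJ}(g,\partial g)+S_{IJ},\qquad S_{IJ}:=\tfrac12\big(g_{IK}\partial_JH^K+g_{JK}\partial_IH^K\big),$$

where $\mathcal Q$ is quadratic in $\partial g$. We first solve the reduced equations

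$$\mathrm{Ric}-S=2T-(\mathrm{tr}_gT)\,g .\tag{4.3}$$

Call $h$ *symmetric* if it is invariant under rotations about the $z$-axis and under the Minkowski isometry

$$\iota:(t,\varphi,r,z)\mapsto(-t,-\varphi,r,-z).$$

**Lemma 4.1.** *For small $\kappa$ and every $(\xi,\sigma)\in\mathfrak B_\eta$, equation (4.3) has a unique symmetric solution with $\|h\|_{H^{m+1}_\delta}\le C\kappa$. It satisfies*

$$\|h+2\kappa\Phi I_{4\times4}\|_{H^{m+1}_\delta}\le C\kappa^{3/2}.\tag{4.4}$$

*If $(\xi_k,\sigma_k)\rightharpoonup(\xi,\sigma)$, then $h_k\to h$ in $H^m_\delta$.*

*Proof.* Equation (4.3) has the form

$$\Delta h=\mathcal N(h)-4\kappa\rho\,\mathcal T,\tag{4.5}$$

where

$$\mathcal N(h):=(\delta^{ij}-g^{ij})\partial_i\partial_jh+2\mathcal Q,\qquad \mathcal T:=\frac{W^\flat\otimes W^\flat-\frac12g(W,W)\,g}{\sqrt{-\det g}} .$$

For $j=m$ and $j=m+1$, the map $\mathcal N:H^j_\delta\to H^{j-2}_{\delta-2}$ is smooth near $0$ and vanishes there to second order.

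The matrix $\mathcal T$ is a smooth function of $(x,h,\sqrt\kappa v,\sqrt\kappa\ell)$, equal to $\frac12I_{4\times4}$ when the last three arguments vanish. The functions $\rho$ and $v$ (extended as in Section 2) are bounded in $H^{m-1}$, and $\rho$ has support in a fixed compact set away from the axis.

Therefore $h\mapsto\Delta^{-1}(\mathcal N(h)-4\kappa\rho\mathcal T)$ preserves a ball of radius $C\kappa$ in $H^{m+1}_\delta$. On that ball it has Lipschitz constant $O(\kappa)$ in both $H^{m+1}_\delta$ and $H^m_\delta$.

This map preserves symmetry. Indeed, $X(\bar\alpha)=\overline{X(\alpha)}$ and reflection reverses $D$, so $\iota_*v=-v$. For symmetric $h$, (4.1) then gives $\iota_*W=-W$, and $T$ is invariant. The reduced operator commutes with linear isometries of $g_0$.

The contraction principle now yields $h$. Since $\rho\,\mathcal T=\frac12\rho I_{4\times4}+O(\sqrt\kappa)$ in $H^{m-1}$ and $\mathcal N(h)=O(\kappa^2)$, estimate (4.4) follows from (4.5).

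Under weak convergence, $\rho_k$ and $v_k$ converge uniformly and are bounded in $H^{m-1}$, so they converge in $H^{m-2}$. Also $\ell_k\to\ell$. The contraction estimate in $H^m_\delta$ gives $h_k\to h$. □

### 4.2. The motion of the dust.

In this subsection the Christoffel symbols refer to the coordinates $(t,\varphi,y_1,y_2)$, and the index $a$ denotes a $y$-component. With the metric of Lemma 4.1, define

$$\mathcal E^a:=\Big(\partial_a\Phi-\frac{\ell^2}{r^3}\,\delta^a_1-\frac1\kappa\,\Gamma^a_{JK}W^JW^K\Big)\circ X .\tag{4.6}$$

**Lemma 4.2.** *The map $\mathcal E:\mathfrak B_\eta\to\mathcal Y$ is weakly sequentially continuous, and $\|\mathcal E\|_{\mathcal Y}\le C\sqrt\kappa$. If $(\xi,\sigma)$ solves (3.1) with this $\mathcal E$ and $\sigma>0$, then $\nabla_WW=0$ and $\mathrm{div}_gT=0$.*

*Proof.* All remainders below are measured in $H^m$, as functions of $y$. For $g_0$, the only nonzero symbol $\Gamma^a_{JK}$ is $\Gamma^1_{\varphi\varphi}=-r$. The symbols of $g$ differ from those of $g_0$ by $O(\kappa)$. By stationarity and (4.4),

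$$\Gamma^a_{tt}=-\tfrac12g^{aK}\partial_Kg_{tt}=\kappa\,\partial_a\Phi+O(\kappa^{3/2}).$$

From (4.1),

$$W^t=1+O(\kappa),\qquad W^\varphi=\frac{\sqrt\kappa\,\ell}{r^2}+O(\kappa),\qquad W^a=\sqrt\kappa\,v^a .$$

It follows that

$$\Gamma^a_{JK}W^JW^K=\kappa\Big(\partial_a\Phi-\frac{\ell^2}{r^3}\delta_1^a\Big)+O(\kappa^{3/2}),$$

which is the asserted bound.

The reflection symmetry of $\mathcal E$ follows from $\iota^*g=g$ and $\iota_*W=-W$. Under weak convergence, $h_k\to h$ in $C^1_{loc}$ by Lemma 4.1. So $\mathcal E_k\to\mathcal E$ uniformly, and hence weakly in $\mathcal Y$.

Now let (3.1) hold with $\sigma>0$. Then $\sigma(1+\varepsilon y_1)^{-3}=\ell^2/r^3$, and (2.4) and (4.6) turn (3.1) into

$$\kappa\,(v\cdot\nabla_yv)^a+\Gamma^a_{JK}W^JW^K=0 .$$

Thus $\nabla_WW$ lies in the span of $\partial_t$ and $\partial_\varphi$. These are Killing fields, and their inner products with $W$ are constant by (4.1). So $\nabla_WW$ is also orthogonal to their span. Since $g$ is nondegenerate on that span, $\nabla_WW=0$.

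Finally, in Cartesian coordinates, stationarity, axial symmetry and (2.4) give

$$\mathrm{div}_g\Big(\frac{\rho\,W}{\sqrt{-\det g}}\Big)=\frac{\partial_I(\rho W^I)}{\sqrt{-\det g}}=0 .$$

Together with $\nabla_WW=0$, this yields $\mathrm{div}_gT=0$. □

**Proof of Theorem 1.2:** Take $\kappa$ so small that $C\sqrt\kappa\le\delta_0$. By Lemmas 3.3 and 4.2, there is $(\xi,\sigma)$ for which the metric of Lemma 4.1 satisfies (4.3) and $\mathrm{div}_gT=0$.

It remains to remove the gauge term $S$. By (4.3), the Einstein tensor equals $2T+S-\frac12(\mathrm{tr}_gS)g$. The contracted Bianchi identity therefore shows that $S-\frac12(\mathrm{tr}_gS)g$ is divergence free. In Cartesian coordinates this is a homogeneous linear system

$$g^{ij}\partial_i\partial_jH^I=b^{Ij}_K\,\partial_jH^K,\qquad |b|\le C|\partial h| .$$

We have $H\in H^m_{\delta-1}\subset H^2_\delta$ and $|h|+\langle x\rangle|\partial h|\le C\kappa$. Hence

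$$\|H\|_{H^2_\delta}\le C\|\Delta H\|_{H^0_{\delta-2}}\le C\kappa\|H\|_{H^2_\delta}.$$

For small $\kappa$ this forces $H=0$, and so $S=0$.

The field $W$ is close to $\partial_t$, hence timelike. Put

$$u:=\frac{W}{\sqrt{-g(W,W)}},\qquad \mu:=\frac{-g(W,W)}{\sqrt{-\det g}}\;\kappa\rho .$$

Then $T=\mu\,u^\flat\otimes u^\flat$, and (1.2) holds. The regularity and properties (i)-(iii) follow from the construction and from $h\in H^{m+1}_\delta$.

For (iv), note that $g$ is uniformly close to $g_0$. So $|dx/dt|\le2$ on causal curves, and the slices $t=\text{const}$ are Cauchy surfaces. On a future-directed causal geodesic, the conserved energy associated with $\partial_t$ is comparable to the derivative of $t$ with respect to the affine parameter. The velocity of the geodesic thus stays bounded, and the geodesic is complete. □
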